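\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{rem}{\paragraph{Remark}}{\qed\vspace{1em}}
\newenvironment{dem}{\paragraph{Proof}}{\qed\vspace{1em}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\OF}{\mathcal{O}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\TN}{\mathrm{T}_N}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
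\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\uo}{\underline{\omega}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\cl}{cl}

\title{The $p$-adic Gross-Zagier Formula over Totally Real Fields in Arbitrary Slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}

We remove the ordinarity hypothesis from the $p$-adic Gross-Zagier formula for Heegner points on Shimura curves over a totally real field $F$. Let $f$ be a Hilbert newform of parallel weight $2$ and level prime to $p$, and choose a root of its Hecke polynomial at each prime above $p$. We construct the corresponding cyclotomic $p$-adic $L$ function over a CM extension $E$. Whenever the chosen Frobenius eigenspaces split the Hodge filtration, and so define a $p$-adic height, its central derivative is an explicit multiple of the height of a Heegner point. There is no bound on the slopes, $p$ may ramify in $F$, and each prime above $p$ may be split or inert in $E$.

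In the analytic part we show that the analytic kernel is nearly overconvergent. In the geometric part we express the local heights above $p$ by overconvergent functions on the Shimura curve. They can contribute only if $f$ has a companion form, which we exclude by deforming the weight.

\section*{R\'esum\'e}

Nous d\'emontrons la formule de Gross-Zagier $p$-adique sur un corps totalement r\'eel sans hypoth\`ese d'ordinarit\'e. Elle vaut pour tout raffinement non critique, de pente quelconque, les places au-dessus de $p$ \'etant d\'ecompos\'ees ou inertes dans l'extension CM.

\tableofcontents

\section{Introduction}

Perrin-Riou \cite{PR} proved a $p$-adic analogue of the formula of Gross and Zagier \cite{GZ} for ordinary newforms of weight $2$ over $\Q$. Using Zhang's intersection numbers on Shimura curves \cite{Zh}, Ma \cite{Ma} and Disegni \cite{D1} extended it to totally real fields. Disegni then treated general characters, non-split primes, higher weights and Hida families \cite{D2,D3,D4}. In all of these theorems the form is ordinary, or nearly ordinary, at every prime above $p$.

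Over $\Q$, the supersingular case is due to Kobayashi \cite{Kob}. B\"uy\"ukboduk, Pollack and Sasaki \cite{BPS} treat the critical slope, and another approach is given in \cite{BN}. Over totally real fields, a footnote in the introduction of \cite{D1} reports non-ordinary results in a preliminary version of that paper, conditional on a construction of the $p$-adic $L$ function. We know of no unconditional result. Note that at a supersingular place with $F_v\neq\Q_p$ neither root has small slope, so a general theorem has to allow large slopes.

Let $F\neq\Q$ be a totally real field of degree $n$, and $p$ an odd prime. Let $f$ be a newform of parallel weight $2$, trivial central character and level $N$ prime to $p$. Let $E/F$ be a totally imaginary quadratic extension, with character $\epsilon$ and relative discriminant $D$ prime to $Np$. We make the assumptions of \cite{Zh}: $\epsilon(N)=(-1)^{n-1}$, and a prime splits in $E$ if it divides $2$ or if its square divides $N$.

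Let $B$ be the quaternion algebra ramified at all infinite places but one and at the finite places $w$ with $\epsilon_w(N)=-1$. Let $R\supset\OF_E$ be an order of $B$ of discriminant $N$, and $X/F$ the Shimura curve of level $\widehat F^\times\widehat R^\times$. Let $\eta$ be the sum of the conjugates over $E$ of a Heegner point of conductor $1$, divided by $[\OF_E^\times:\OF^\times]$. Subtracting Hodge classes from $\eta$ gives $z\in\Jac(X)(E)\otimes\Q$. We write $z_f$ for its $f$-isotypic component.

For $v\mid p$, let $q_v$ be the norm of the corresponding prime $\PP_v$. A \textbf{refinement} $\alpha=(\alpha_v)_{v\mid p}$ is a choice of a simple root $\alpha_v$ of each polynomial $x^2-a(\PP_v,f)x+q_v$. The other root is denoted by $\beta_v$. For an embedding $\tau:F\to\Qpb$ inducing $v$, put
$$H_\tau=H^1_{dR}(X/F)\otimes_{F,\tau}\Qpb.$$
Since $X$ has good reduction at $v$, the $q_v$-power Frobenius $\Fr$ acts linearly on $H_\tau$. The $f$-part $H_{\tau,f}$ is a plane, on which $\Fr$ has eigenvalues $\alpha_v,\beta_v$. We call $\alpha$ \textbf{non-critical} if
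$$H_{\tau,f}=\Fil^1H_{\tau,f}\oplus H_{\tau,f}^{\Fr=\alpha_v}\quad\text{for every }\tau.$$
This is exactly the condition under which these eigenlines define a $p$-adic height pairing $\langle\cdot,\cdot\rangle_\alpha$; see subsection \ref{heights} for the normalization. It holds if all $\alpha_v$ are units.

For a continuous character $\kappa$ of $\Z_p^\times$, let $\bK(\kappa)$ be the Rankin-Selberg kernel of subsection \ref{kernel}. In \cite{Ma} the $p$-adic $L$ function is obtained by applying Hida's projector to this kernel. In section \ref{linear} we define a substitute $l_\alpha$, which depends only on the $q$-expansion of its argument.

\begin{thm}\label{thmA}
For every refinement $\alpha$, the function $L_{p,\alpha}(\kappa)=l_\alpha(\bK(\kappa))$ is defined and rigid analytic on the whole space of characters of $\Z_p^\times$. For $\kappa$ of finite order, it is the coefficient of the $p$-stabilization $f_\alpha$ in the classical form $\bK(\kappa)$. If all $\alpha_v$ are units, it is the cyclotomic restriction of the $p$-adic $L$ function of \cite{Ma}.
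\end{thm}

The Rankin-Selberg method expresses this coefficient as an explicit multiple of the central value of the twisted $L$ function of $f$ over $E$. That computation (\cite[\S4.4]{D1}, \cite[Proposition 6.1]{Ma}) takes place over $\mathbb C$ and does not see the valuation of $\alpha_v$. We will not need it. Put
$$L'_{p,\alpha}(1)=\frac{d}{ds}L_{p,\alpha}(\langle\cdot\rangle^s)\Big|_{s=0}.$$

\begin{thm}\label{thmB}
For every non-critical refinement $\alpha$, we have $L_{p,\alpha}(1)=0$ and
$$L'_{p,\alpha}(1)=\left(\prod_{v\mid p}\frac{(\alpha_v-1)(\alpha_v-\epsilon(\PP_v))^2}{(\alpha_v+1)(\alpha_v^2-q_v)}\right)\langle z_f,z_f\rangle_\alpha.$$
\end{thm}

The product is finite and non-zero, since $\alpha_v\neq\beta_v$ and $\alpha_v$ has complex absolute value $q_v^{1/2}$. When the $\alpha_v$ are units and all primes dividing $2Np$ split in $E$, this is \cite[Theorem 1.1]{Ma}.

\begin{rem}
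The comparison of two kernels and the use of norm relations are due to Perrin-Riou, and we take the computations outside $p$ from \cite{Zh,Ma}. Section \ref{nearly} adapts to Hilbert modular forms the method of Graham, Pilloni and Rodrigues Jacinto \cite{GPR}, which follows work of Urban \cite{Urb} and Andreatta-Iovita \cite{AI}. The main new point is section \ref{above}. There we determine which eigenvalues can occur in the series of local heights, instead of estimating its coefficients.

We do not treat $p$ dividing $ND$, non-trivial ring class characters or higher weights, so the theorem does not contain the ordinary results of \cite{D2,D3,D4}. Also, in large slope a $p$-adic $L$ function is not determined by its values at characters of finite order. Ours is the one given by the Rankin-Selberg construction, and we do not compare it with those of \cite{BH}.
\end{rem}

Here is an application, proved in subsection \ref{application}.

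\begin{cor}\label{corC}
Suppose that $f$ corresponds to an elliptic curve $A/F$ without complex multiplication over $\overline F$, and that $a(\PP_v,f)^2\neq4q_v$ for all $v\mid p$.
\begin{enumerate}
\item Every refinement is non-critical, so that Theorem \ref{thmB} applies to all of them.
\item If $L'_{p,\alpha}(1)\neq0$ for some $\alpha$, then $L(A_E,s)$ has a simple zero at $s=1$, the group $A(E)$ has rank one, and the Tate-\v Safarevi\v c group of $A_E$ is finite.
\item Conversely, if $L(A_E,s)$ has a simple zero at $s=1$ and $F_v=\Q_p$ for at least one $v$, then $L'_{p,\alpha}(1)\neq0$ for some $\alpha$.
\end{enumerate}
\end{cor}

\paragraph{Notations and conventions}
We fix embeddings of $\overline\Q$ into $\mathbb C$ and $\Qpb$, and write:\\
$\OF$: the ring of integers of $F$, and $\OF_p=\OF\otimes\Z_p$;\\
$|I|$: the absolute norm of a fractional ideal $I$;\\
$\PP$: the product of the $\PP_v$;\\
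$r(I)$: the number of ideals of $\OF_E$ of norm $I$, which is $0$ if $I$ is not integral;\\
$\mathrm V_J$: the operator $q^I\mapsto q^{IJ}$ on $q$-expansions $\sum a(I)q^I$;\\
$\log_p$: the logarithm with $\log_pp=0$.\\
The letter $Q$ denotes a prime of $F$ not dividing $p$. Analytic spaces and neighbourhoods are those of Berkovich. They are defined over a large finite extension of $\Q_p$, and scalars are extended to $\Cp$ when needed. Frobenius elements are geometric.

\bigskip
\centerline{\Large Part I. Analytic part}

\section{The linear form $l_\alpha$}\label{linear}

\subsection{Fredholm series}

Let $M$ be an ideal divisible by $N$ and prime to $p$. Let $\cQ_M$ be the space of all formal series $g=\sum a(I,g)q^I$ over $\Cp$, indexed by the non-zero integral ideals prime to $M$. The polynomial ring $\TT_M$ in the variables $\T(Q)$, $Q\nmid M$, and $U_v$, $v\mid p$, acts on it by
$$a(I,\T(Q)g)=a(IQ,g)+|Q|\,a(I/Q,g),\qquad a(I,U_vg)=a(I\PP_v,g).$$
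The usual recursion gives $\T(I)\in\TT_M$ with $a(I,g)=a(1,\T(I)g)$. Let $\m$ be the maximal ideal generated by the $\T(Q)-a(Q,f)$ and the $U_v-\alpha_v$. Put $U=\T(p\OF)$, and let $\alpha_p\neq0$ be its residue modulo $\m$. For $M\mid M'$, we write $g|_{M'}$ for the series obtained by keeping only the indices prime to $M'$.

If $U$ is a compact operator on a Banach space $\cB$, let $\pi$ be its Riesz projector for the eigenvalue $\alpha_p$. It has finite rank, and is a limit in norm of polynomials in $U$ \cite[\S7]{Ser}. We call $g\in\cQ_M$ a \textbf{Fredholm series} if $g=\iota(b)$, where $b$ lies in such a space $\cB$ and $\iota:\cB\to\cQ_M$ is a linear map such that:
\begin{itemize}
\item $\iota$ commutes with $U$, and each coefficient $a(I,\iota(\cdot))$ is continuous;
\item $\iota(\pi\cB)$ lies in a finite dimensional $\TT_M$-submodule of $\cQ_M$.
\end{itemize}
We then put $e'g=\iota(\pi b)$, let $eg$ be the $\m$-primary component of $e'g$, and define
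$$l_\alpha(g)=a(1,eg).$$

\begin{lem}\label{fredholm}
The series $e'g$ and $eg$ depend only on $g$. The Fredholm series form a $\TT_M$-module, on which $e'$ and $e$ are $\TT_M$-linear. If $g$ is Fredholm, so is $g|_{M'}$, and $e'(g|_{M'})=(e'g)|_{M'}$.
\end{lem}

\begin{dem}
Suppose $\iota_1(b_1)=\iota_2(b_2)$. Choose polynomials $R_j$ such that $R_j(U)$ tends to the projector $\pi_1\oplus\pi_2$ of $\cB_1\oplus\cB_2$. Then $\iota_1(\pi_1b_1)$ and $\iota_2(\pi_2b_2)$ are both the coefficientwise limit of $R_j(U)g$. The other assertions follow by taking direct sums, and by composing $\iota$ with an element of $\TT_M$ or with restriction.
\end{dem}

\subsection{The case of modular forms}

We view modular forms as elements of $\cQ_N$. Let $\cM$ be the closure, for the sup norm, of the union of the spaces $\cM_2(Np^j)$ of classical forms of parallel weight $2$ and trivial central character. Put $f_\alpha=\prod_v(1-\beta_v\mathrm V_{\PP_v})f$.

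\begin{lem}\label{classical}
Every $g\in\cM_2(Np^j)$ is Fredholm, and $eg=l_\alpha(g)f_\alpha$. Moreover
$$l_\alpha(f)=\prod_{v\mid p}\frac{\alpha_v^2}{\alpha_v^2-q_v}.$$
\end{lem}

\begin{dem}
Take $j\geq1$ and $\cB=\cM_2(Np^j)$. By strong multiplicity one, its $f$-isotypic part has the basis $\mathrm V_If$, $I\mid p^j$. This is a tensor product over $v$, and on the factor at $v$ the eigenvalues of $U_v$ are $\alpha_v,\beta_v,0,\dots,0$. So the $\m$-primary part is the line spanned by $f_\alpha$. Finally $a(\PP_v^i,f)=(\alpha_v^{i+1}-\beta_v^{i+1})/(\alpha_v-\beta_v)$, which gives $l_\alpha(f)=\prod\alpha_v/(\alpha_v-\beta_v)$.
\end{dem}

\begin{lem}\label{chebotarev}
Let $g=\iota(b)\in\cM$ be Fredholm, with $\iota$ bounded for the sup norm. If $e((\ft g)|_M)=0$ for some $M$ and some $\ft\in\TT_N\setminus\m$, then $eg=0$.
\end{lem}

\begin{dem}
The series $e'g$ is a uniform limit of series $R_j(U)g$. Hence the finite dimensional module $C=\TT_Ne'g+\Cp f_\alpha$ lies in $\cM$.

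Given $Q\nmid N$, choose primes $Q_j\nmid M$ whose Frobenius elements tend to that of $Q$ in the Galois group of the maximal extension unramified outside $Np\infty$. The Galois representations of classical eigenforms show that $\T(Q_j)\to\T(Q)$ pointwise on classical forms. As these operators have norm at most $1$, the same holds on $\cM$. Thus $\TT_M$ and $\TT_N$ have the same image in $\mathrm{End}(C)$.

Since $a(I,\cdot)=a(1,\T(I)\,\cdot)$, restriction to $\cQ_M$ is therefore injective on $C$ and commutes with $e$. So $\ft eg=0$, and $\ft$ is invertible on $\m$-primary elements.
\end{dem}

\section{Nearly overconvergent Hilbert modular forms}\label{nearly}

\subsection{The operator $U$}

We use the constructions of \cite[Chapters I, II]{Katz}, and canonical subgroups as in \cite{KL,AIP}. Choose an integer $N'\geq4$ prime to $p$ and divisible by $ND$, and representatives $\mathfrak a$ of the narrow ideal classes prime to $N'p$. Let $Y$ be a smooth toroidal compactification of the Hilbert moduli space of level $\mu_{N'}$, with one component for each $\mathfrak a$. On this component, a form $\sum a(I)q^I$ has the expansion $\sum_{\xi\in\mathfrak a^{-1}}a(\xi\mathfrak a)q^\xi$ at infinity. Let $\uo$ be the determinant of the Hodge bundle. Let $Y(\rho)$ be the locus where the Hasse invariant has valuation at most $\rho$, so that $Y(0)$ is the ordinary locus.

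Let $\cA\to Y$ be the affine bundle of $\OF$-linear splittings of the Hodge filtration of the relative $H^1_{dR}$. Over $Y(0)$ the unit root splitting is a section, with compact image $Z$. It makes $\cA$ a vector bundle over $Y(0)$, with local coordinates $y_\tau$ whose absolute values are well defined.

For small $\rho$, division by the canonical subgroup is a finite flat map $\varphi:Y(\rho/p)\to Y(\rho)$. The isogeny identifies $\varphi^*\cA$ with $\cA$, so $\varphi$ lifts to a finite flat map on $\cA$, still denoted by $\varphi$. Over $Y(0)$, taking inverse images under $\varphi$ divides each $|y_\tau|$ by $p$.

Let $\cN$ be the space of germs along $Z$ of analytic sections of $\uo^2$ on $\cA$, of level $K_0(N)$ and trivial central character. As usual, the last conditions mean invariance under a finite group after pull-back to full level $N'$, and averaging over this group gives the trace to level $N$. Restriction to $Z$ produces a $p$-adic modular form, and hence a map $\iota:\cN\to\cQ_N$.

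Isogenies preserve the unit root splitting, and $\cN$ does not depend on the auxiliary level or on the compactification. So the Hecke correspondences give an action of $\TT_N$ on $\cN$, compatible with $\iota$. The operator $U$ is a constant multiple of the trace along $\varphi$.

\begin{prop}\label{compact}
The set $Z$ has a basis of compact neighbourhoods $\cV$ such that $U$ is a compact operator on $H^0(\cV,\uo^2)$. The generalized $\alpha_p$-eigenspace does not depend on $\cV$. Consequently every element of $\iota(\cN)$ is Fredholm, with $\iota$ bounded for the sup norm.
\end{prop}

\begin{dem}
Let $Z_\delta$ be the set $\{\max|y_\tau|\leq\delta\}$ over $Y(0)$. A given open neighbourhood of $Z$ contains some $Z_\delta$. Inside it choose a compact analytic domain $\cV'$, stable under the finite group, which is a neighbourhood of $Z_{\delta/p}$ and whose part over $Y(0)$ lies in $Z_\delta$. Let $\cV$ be the part of $\cV'$ over $Y(\rho)$.

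As $\rho\to0$, the compact sets $\varphi^{-1}\cV$ decrease to a subset of $Z_{\delta/p}$. They also lie over $Y(\rho/p)$. So for small $\rho>0$, the set $\varphi^{-1}\cV$ lies in the interior of $\cV$. Restriction from $\cV$ to $\varphi^{-1}\cV$ is then compact, and $U$ factors through it.

The compact sets $\varphi^{-j}\cV$ decrease to $Z$. Thus, for any neighbourhood of $Z$, some power of $U$ maps the sections on it into $H^0(\cV,\uo^2)$. Since $\alpha_p\neq0$, the generalized eigenspace is that of the space of germs. In $\cN$ it is therefore finite dimensional and $\TT_N$-stable.
\end{dem}

\subsection{The analytic kernel}\label{kernel}

Extend each character $\kappa$ of $\Z_p^\times$ by zero to $\Z_p$, and put
$$\Theta(\kappa)=\sum_{I}\kappa(|I|)\,r(I)q^I,\qquad
\bE(\kappa)=\sum_{(I,p)=1}\ \sum_{J\mid I}\epsilon(J)\kappa(|J|)^{-2}q^I,$$
$$\bK(\kappa)=\tr_D\big(\Theta(\kappa)\cdot\mathrm V_N\bE(\kappa)\big).$$
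Here $\tr_D$ is the trace from tame level $ND$ to tame level $N$. This is the kernel of \cite[\S6.3]{Ma} at the character $J\mapsto\kappa(|J|)$ of $E$, except that we have kept only the terms of the Eisenstein series of index prime to $p$. Since $\Theta(\kappa)$ is supported on such indices, the coefficients of $\bK(\kappa)$ at multiples of $\PP$ are unchanged. The form $\bK(\kappa)$ is classical if $\kappa$ has finite order. In general it is the integral of $\kappa$ against a measure with values in $\cM$.

\begin{prop}\label{family}
On every affinoid of the space of characters, $\kappa\mapsto\bK(\kappa)$ lifts to an analytic map with values in $\cN\cap H^0(\cV,\uo^2)$, for some $\cV$ as in Proposition \ref{compact}.
\end{prop}

We need the following form of the three circles theorem; compare \cite{GPR}.

\begin{lem}\label{circles}
Let $\cU_0\subset\cU$ be compact strictly analytic domains in a smooth variety, with $\cU$ a neighbourhood of $\cU_0$. Let $C,\delta>0$, and let $G_k$ be analytic functions on $\cU$ with $\|G_k\|_{\cU}=O(C^k)$ and $\|G_k\|_{\cU_0}=O(p^{\delta k})$. Then $\|G_k\|=O(p^{2\delta k})$ on some neighbourhood of $\cU_0$.
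\end{lem}

\begin{dem}
Choose a formal model of $\cU$ in which $\cU_0$ is open. Passing to finite affine coverings, we may assume that $\cU$ and $\cU_0$ have flat models $\mathrm{Spf}\,S$ and $\mathrm{Spf}\,S\langle1/H\rangle$. As $S/p$ is noetherian, its $H$-power torsion is killed by some $H^a$. By induction on $j$, if $G\in S$ is divisible by $p^j$ in $S\langle1/H\rangle$, then $H^{aj}G\in p^jS$. Apply this to a fixed multiple of $p^{ck}G_k$, with $c$ a large integer and $j=\lfloor(c-\delta)k\rfloor$. We get $|G_k|=O(p^{\delta k}|H|^{-ack})$, which is $O(p^{2\delta k})$ where $|H|^{ac}\geq p^{-\delta}$.
\end{dem}

\paragraph{Proof of Proposition \ref{family}}
We work on the component indexed by $\mathfrak a$. Let $P\to Y$ be the torsor of bases of $H^1_{dR}$ compatible with $\OF$, the Hodge filtration and the polarization. Its group is the Borel subgroup of $\Res_{F/\Q}\mathrm{SL}_2$, with coordinates $(t_\tau,y_\tau)$, and $\cA$ is its quotient by the torus. The unit root splitting maps the Igusa tower to $P$, equivariantly for $\OF_p^\times$. Let $\widetilde Z$ be the image. Put
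$$\Gamma_m=\{|t_\tau-1|\leq p^{-m},\ |y_\tau|\leq p^{-2m}\},\qquad P_m=\widetilde Z\cdot\Gamma_m.$$
Then $P_m$ is a compact analytic domain. Its ring of functions embeds isometrically into $\mathbb V\widehat\otimes\OF(\Gamma_m)$, where $\mathbb V$ is Katz's ring of functions on the Igusa tower. This tower is irreducible \cite{DR}, so the norm of $\mathbb V$ is the sup norm on $q$-expansions. A form $g$ of parallel weight $j$ becomes $\N(t)^jg$, where $\N(t)=\prod t_\tau$.

\emph{The theta series.} The Gauss-Manin connection gives commuting algebraic derivations $\nabla_\tau$ on $P$. In these coordinates they are
$$\nabla_\tau=t_\tau^2\Big(\vartheta_\tau+y_\tau t_\tau\frac{\partial}{\partial t_\tau}-y_\tau^2\frac{\partial}{\partial y_\tau}\Big),\qquad\vartheta_\tau q^\xi=\tau(\xi)q^\xi.$$
Put $\nabla=|\mathfrak a|\prod\nabla_\tau$ and $\vartheta=|\mathfrak a|\prod\vartheta_\tau$, so that $\vartheta q^I=|I|q^I$. The two partial derivatives have norms at most $p^m$ and $p^{2m}$. Hence $\|\nabla-\vartheta\|\leq p^{-m}$ on $\mathbb V\widehat\otimes\OF(\Gamma_m)$.

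Fix $j$, and take $m\geq\ord_p(p^j!)$. A product of the operators $\vartheta-i$ over $p^j$ consecutive integers $i$ has norm at most $|p^j!|_p$, and so the same holds for $\nabla$. Cutting $\prod_{i<k}(\nabla-i)$ into such blocks gives
\begin{equation}\label{binom}
\Big\|\binom{\nabla}{k}\Big\|\leq\frac{|p^j!|_p^{\lfloor k/p^j\rfloor}}{|k!|_p}=O\big(p^{k/p^j}\big).
\end{equation}
Let $\theta$ be the classical form of weight $1$ and level $D$ with coefficients $r(I)$. For a polynomial $\psi$, put $A_1(\psi)=\psi(\nabla)\theta$, and write $\psi_k(x)=\binom xk$. Then $A_1(\psi_k)$ is $O(p^{k/p^j})$ on $P_m$. It is $O(C^k)$ on any fixed compact domain, since $\nabla$ is a bounded operator there.

\emph{The Eisenstein series.} Let $E_i$ be the classical Eisenstein series of weight $2i+1$ and level $ND$ with coefficients $\sum_{J\mid I/N}\epsilon(J)|J|^{2i}$. Its constant terms are $O(C^i)$ by \cite{DR}. So $\|E_i\|_Y=O(C^i)$, by the $q$-expansion principle. Let $E_i^\flat$ be the part of $E_i$ of index prime to $p$. It is obtained by applying fixed Hecke correspondences at $p$, whose norms grow at most exponentially with the weight. So, after enlarging $C$, it is $O(C^i)$ on a fixed $Y(\rho)$ with $\rho>0$.

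For $\psi=\sum c_ix^i$, put $A_2(\psi)=\sum c_iE_i^\flat$, a function on the part of $P$ over $Y(\rho)$. On $P_m$ it equals
$$\N(t)\sum_{(I,p)=1}\ \sum_{J\mid I/N}\epsilon(J)\,\psi\big(\N(t)^2|J|^2\big)q^I.$$
The argument of $\psi$ is within $p^{-m}$ of an integer. So the estimate \eqref{binom} also holds for $\|A_2(\psi_k)\|_{P_m}$.

\emph{The product.} By Lemma \ref{circles}, for every $\delta>0$ both $A_1(\psi_k)$ and $A_2(\psi_k)$ are $O(p^{\delta k})$ on some neighbourhood of $\widetilde Z$. Let $LA_h$ be the Banach space of functions on $\Z_p$ which are analytic on the cosets of $p^h\Z_p$. By Amice's theorem it has the orthonormal basis $\lfloor k/p^h\rfloor!\,\psi_k$. Hence $A_1$ and $A_2$ extend continuously to $LA_h$, with values in the functions on a neighbourhood of $\widetilde Z$.

For $h$ large, $\kappa\mapsto\kappa^{\pm1}\in LA_h$ is analytic on the given affinoid. The functions $A_1(\kappa)$ and $A_2(\kappa^{-1})$ then depend analytically on $\kappa$, and have $q$-expansions $\Theta(\kappa)$ and $\mathrm V_N\bE(\kappa)$.

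An element $a\in\OF_p^\times$ sends $A_i(\psi)$ to $\N(a)A_i(\psi(\N(a)^2\,\cdot))$. This is clear for monomials, and follows in general by continuity. So $A_1(\kappa)A_2(\kappa^{-1})$ transforms by $\N(a)^2$. For $m$ large, our neighbourhood of $\widetilde Z$ contains a smaller one which is a torsor under $\OF_p^\times\cdot\{|t_\tau-1|\leq p^{-m}\}$ over a neighbourhood of $Z$. As $\OF_p^\times$ is Zariski dense in this group, the product descends to a section of $\uo^2$ near $Z$. Its trace to level $N$ is the required lift.\qed

\subsection{The $p$-adic $L$ function}

We can now prove Theorem \ref{thmA}. The form $l_\alpha\circ\iota$ is continuous on $\cN\cap H^0(\cV,\uo^2)$, since it factors through $\pi$. So $L_{p,\alpha}$ is analytic, by Proposition \ref{family}. The second assertion is Lemma \ref{classical}.

Suppose that the $\alpha_v$ are units, and let $g=\bK(\kappa)$. Split its lift according to whether the eigenvalues of $U$ have absolute value $\geq1$ or $<1$. The first part maps to Hida's projection $e_{\rm ord}g$, which is classical. The second is killed by $\pi$. So $l_\alpha(g)$ is the coefficient of $f_\alpha$ in $e_{\rm ord}g$, which is the definition in \cite[\S\S3.2, 6.3]{Ma}. This proves the theorem.

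Put $\Phi=\frac{d}{ds}\bK(\langle\cdot\rangle^s)|_{s=0}$. Proposition \ref{family} also gives
\begin{equation}\label{deriv}
\Phi\in\cM\cap\iota(\cN),\qquad L'_{p,\alpha}(1)=l_\alpha(\Phi).
\end{equation}

\section{$q$-expansion of the analytic kernel}

Let $I$ be prime to $ND$. Let $S(I)$ be the finite set of $x\in F$ such that $x$ and $y=1-x$ are totally positive, and $xDI$ and $yDI/N$ are integral. Let $S^\flat(I)$ be the subset where both ideals are prime to $p$.

We quote the formula of \cite[\S7.3]{Ma}; see also \cite[\S4.5]{D1}. Its proof uses only that $D$ is prime to $2Np$. With the divisor sums written as products, it says that for $\PP\mid I$,
\begin{equation}\label{coeff}
a(I,\bK(\kappa))=\sum_{x\in S^\flat(I)}r(xDI)\,\kappa(|xI|)\prod_{Q\mid yDI/N}s_Q(\kappa).
\end{equation}
Here, with $i=\ord_Q(yDI/N)$,
$$s_Q(\kappa)=\begin{cases}\sum_{j=0}^i\epsilon(Q)^j\kappa(|Q|)^{-2j},&Q\nmid D;\\
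1+\epsilon_Q(-xy)\kappa(|Q|)^{-2i},&Q\mid D.\end{cases}$$
Put $\delta=2^{\#\{w\mid D\,:\,w\mid yDI\}}$ and
$$c(x,I)=\sum_Q\delta\,r(xDI)\,r(yDI/NQ)\ord_Q(yIQ/N)\log_p|Q|.$$
The sum is over the primes $Q\nmid p$, non-split in $E$, such that for all $w\mid D$ we have $\epsilon_w(-xy)=-1$ if and only if $w=Q$. Define $\Xi\in\cQ_{ND}$ by
$$a(I,\Xi)=\sum_{x\in S(I)}c(x,I).$$

\begin{prop}\label{analytic}
We have $L_{p,\alpha}(1)=0$. Moreover $R_1\Phi=R_2\Xi$ in $\cQ_{ND}$, where
$$R_1=\prod_{v\mid p}U_v^2(U_v+1),\qquad R_2=\prod_{v\mid p}(U_v-1)(U_v-\epsilon(\PP_v))^2.$$
\end{prop}

\begin{dem}
Consider a term of \eqref{coeff} with $r(xDI)\neq0$. For finite $w\nmid D$ we have $\epsilon_w(-xy)=\epsilon_w(yI)$. The product formula and $\epsilon(N)=(-1)^{n-1}$ then give
$$\prod_{w\nmid D\infty}\epsilon_w(yI/N)\prod_{w\mid D}\epsilon_w(-xy)=-1.$$
If $w\mid D$ and $w\nmid yDI$, then $-xy=y^2(1-y^{-1})$ is a square at $w$. It follows that some $s_Q(1)$ vanishes. Thus $U\bK(1)=0$, and $L_{p,\alpha}(1)=0$.

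A vanishing factor $s_Q$ has derivative $(i+1)\log_p|Q|$ if $Q$ is inert, and $2i\log_p|Q|$ if $Q$ is ramified. Hence
$$a(I,\Phi)=\sum_{x\in S^\flat(I)}c(x,I)\qquad\text{for }\PP\mid I.$$

We compare this with $\Xi$ one $x$ at a time. Fix $x$ and the part of $I$ prime to $p$, and let $j_v=\ord_vI$ vary. The contributions of $x$ to $\Xi$ and to $\Phi$ are the same constant times $\prod_v A_v(j_v)$ and $\prod_v A_v^\flat(j_v)$, where
$$A_v(j)=r(\PP_v^{j+\ord_vx})\,r(\PP_v^{j+\ord_vy}),\qquad A_v^\flat(j)=\mathbf 1_{\ord_vx=\ord_vy=-j}.$$
Write $\varepsilon=\epsilon(\PP_v)$, and let $U_v$ shift $j$. It suffices to show that
$$(U_v-1)(U_v-\varepsilon)^2A_v=U_v^2(U_v+1)A_v^\flat\qquad\text{for }j\geq0.$$
If $x$ is integral at $v$, then $A_v$ is a quadratic polynomial when $\varepsilon=1$, and has period $2$ when $\varepsilon=-1$. So both sides vanish. Otherwise $\ord_vx=\ord_vy=-m<0$, and the identity follows from
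$$\sum_jA_v(j)\zeta^j=\frac{\zeta^m(1+\zeta)}{(1-\zeta)(1-\varepsilon\zeta)^2},\qquad\sum_jA_v^\flat(j)\zeta^j=\zeta^m.$$
\end{dem}

\bigskip
\centerline{\Large Part II. Geometric part}

\section{$p$-adic heights}

From now on $\alpha$ is non-critical. We write $\TN(I)$ for the Hecke correspondences on $X$, for $I$ prime to $N$. They act on the $f$-part of $\Jac(X)$ by $a(I,f)$, also when $I$ is not prime to $p$. ``Degree zero'' means degree zero on each geometric component.

\subsection{The height pairing}\label{heights}

We use the construction of Coleman and Gross \cite{CG}. For its description by Frobenius, and its agreement with Nekov\'a\v r's pairing used in \cite{Ma}, see \cite{Bes}.

Let $W_\tau$ be the sum of $H_{\tau,f}^{\Fr=\alpha_v}$ and of any complements of $\Fil^1$ in the other Hecke components of $H_\tau$. Let $\omega$ be a differential of the third kind on $X\otimes_\tau\Qpb$. Its poles reduce into a finite Frobenius-stable subset $S$ of the special fibre $\overline X$. There is a Frobenius-stable decomposition
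$$H^1_{\rm rig}(\overline X-S)=H_\tau\oplus H',$$
where $\Fr^k=q_v^k$ on $H'$ for some $k\geq1$. Let $\cl(\omega)$ be the first component of the class of $\omega$. Up to sign, its image in $H_\tau/\Fil^1=\mathrm{Lie}\,\Jac(X)$ is the logarithm of the class of the residue divisor.

For a divisor $\cD$ of degree zero, there is a unique $\omega_{\cD}$ with residue divisor $\cD$ and $\cl(\omega_\cD)\in W_\tau$. For disjoint divisors of degree zero on $X_E$, put
\begin{equation}\label{height}
\langle\cD_1,\cD_2\rangle_\alpha=\sum_{w\nmid p}(\cD_1\cdot\cD_2)_w\log_p|w|-\sum_{\sigma:E\to\Qpb}\int_{\sigma\cD_2}\omega_{\sigma\cD_1}.
\end{equation}
The first sum is over finite places of $E$. Its terms are the intersection numbers of extensions of the divisors which are orthogonal to all vertical divisors. The integrals are Coleman integrals. The pairing depends only on the divisor classes, and we extend it $\overline\Q$-bilinearly.

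The logarithm commutes with Hecke operators. Therefore, with $\tau=\sigma|_F$,
\begin{equation}\label{eigen}
\cl(\omega_{\sigma\cD})\in H_{\tau,f}^{\Fr=\alpha_v}\quad\text{if the class of $\cD$ is $f$-isotypic.}
\end{equation}

\subsection{Application to elliptic curves}\label{application}

We deduce Corollary \ref{corC} from Theorem \ref{thmB}. If a refinement is critical at $\tau$, then $\Fr$ preserves the Hodge filtration of $H^1_{dR}(A/F_v)$. By \cite[Theorem 3.15]{BO}, a multiple of the Frobenius endomorphism of the reduction lifts to $A_{F_v}$. It is not an integer, since $\alpha_v\neq\beta_v$. So $A$ has complex multiplication. This proves (1).

By \cite[Theorem C]{Zh}, we have $z_f\neq0$ if and only if $L'(A_E,1)\neq0$. In that case the rank is one and the Tate-\v Safarevi\v c group is finite \cite[Theorem 3.2]{Nek}. This proves (2).

For (3) we compare two heights, as in \cite{Kob,BPS}. Let $\alpha$ and $\alpha'$ differ exactly at a place $v$ with $F_v=\Q_p$, and let $\tau$ be the only embedding inducing $v$. The two eigenlines give two sections of $H_{\tau,f}\to H_{\tau,f}/\Fil^1$. Their difference is an isomorphism onto $\Fil^1H_{\tau,f}$. By Serre duality it is a non-zero quadratic form $\mathfrak q$ on the line $H_{\tau,f}/\Fil^1$, and \eqref{height} gives
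$$\langle z_f,z_f\rangle_\alpha-\langle z_f,z_f\rangle_{\alpha'}=\pm\sum_{\sigma|_F=\tau}\mathfrak q(\log\sigma z_f).$$
As $A(E)$ has rank one, $\mathrm{Gal}(E/F)$ acts on $z_f$ by a sign, so the two terms are equal. They are non-zero because $z_f$ is not torsion. Thus one of the two heights is non-zero.

\section{$p$-adic heights at places outside $p$}

\subsection{The geometric kernel}\label{geomkernel}

Let $\sigma_1(I)=\sum_{J\mid I}|J|$. If $a$ is multiplicative, an \textbf{$a$-derivative} is a function $h$ with $h(IJ)=a(I)h(J)+h(I)a(J)$ for coprime $I,J$.

Let $\widehat\eta$ be the Zariski closure of $\eta$ in Zhang's integral model, plus the vertical correction of \cite[\S4.1]{Zh}. Thus $\widehat\eta$ minus a combination of Hodge classes is orthogonal to all vertical divisors. We quote the following result from \cite[\S4 and Propositions 5.4.8, 6.4.5, 7.1.1]{Zh}, as do \cite[\S10.2]{Ma} and \cite[\S7]{D1}. It is a statement about rational intersection numbers away from $p$, in which ordinarity and the splitting of $p$ play no part.

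\begin{prop}[Zhang]\label{zhang}
There is an ideal $M_0$, prime to $p$ and divisible by $ND$, such that for $I$ prime to $M_0$ with $r(I)=0$,
$$\sum_{w\nmid p}(\widehat\eta\cdot\TN(I)\widehat\eta)_w\log_p|w|=a(I,\Xi)+d(I).$$
Here $d$ is a linear combination of $\sigma_1$, $r$, their derivatives, and coefficients of old forms of level $N$.
\end{prop}

We remove the term $d$ by Hecke operators. First, infinitely many inert primes $Q$ satisfy $a(Q,f)\neq0$. Otherwise $f$ would be induced from a Hecke character of $E$, and $N$ would be $D$ times a norm. This forces $D=\OF$ and $\epsilon(N)=1$, so that $n$ is odd. But for $D=\OF$ the product formula for $\epsilon(-1)$ shows that $n$ is even.

Choose two such primes $Q_0,Q_1\nmid M_0p$, and put $M=M_0Q_0Q_1$. By strong multiplicity one, there is a polynomial $\ft$ over $\overline\Q$ in the $\T(Q)$, $Q\nmid M$, such that:
\begin{itemize}
\item $\ft f=f$, and $\ft$ kills all other eigenforms of level $N$;
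\item $\ft$ kills the functions on the set of geometric components of $X$;
\item $\ft$ is divisible by $\T(Q)-1-|Q|$ for two distinct primes $Q$.
\end{itemize}
Put
$$\cD=\ft\eta,\qquad\cD'=\TN(Q_0Q_1)\cD,\qquad\ft'=\ft^2\,\T(Q_0Q_1)\in\TT_{M_0}\setminus\m.$$
The divisor $\cD$ has degree zero and class $z_f$. Its points have conductor prime to $Q_0$. For $I$ prime to $M$, the points of $\TN(I)\cD'$ have conductor divisible by $Q_0$. So these divisors are disjoint. The \textbf{geometric kernel} is
$$\Psi=\sum_{(I,M)=1}\langle\cD,\TN(I)\cD'\rangle_\alpha\,q^I=\langle z_f,z_f\rangle_\alpha\,(\ft'f)|_M.$$
By \eqref{height} it decomposes as $\Psi=\Psi_{\rm fin}-\sum_\sigma\Psi_\sigma$, where
$$a(I,\Psi_\sigma)=\int_{\sigma\TN(I)\cD'}\omega_{\sigma\cD}.$$

\begin{lem}\label{fin}
We have $\Psi_{\rm fin}=(\ft'\Xi)|_M$.
\end{lem}

\begin{dem}
The operator $\ft$ kills the Hodge classes up to fibres. So $\ft\widehat\eta$ is orthogonal to the vertical divisors, and computes the local heights of $\cD$. By the projection formula and Proposition \ref{zhang}, we have $\Psi_{\rm fin}=(\ft'\Xi+\ft'd)|_M$; all indices which occur are exactly divisible by $Q_0$ and by $Q_1$.

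On such indices $r$ and its derivatives vanish. Old forms are killed by $\ft$. A $\sigma_1$-derivative is a sum of products of local factors, in each of which at most one factor differs from that of $\sigma_1$. So $\sigma_1$ and its derivatives are killed by $\ft$, by its third property.
\end{dem}

\subsection{Comparison of the two kernels}

The next section proves the following.

\begin{thm}\label{local}
For each $\sigma$ there is $\mathfrak s\in\TT_M\setminus\m$ such that $\mathfrak s\Psi_\sigma$ is a Fredholm series and $e(\mathfrak s\Psi_\sigma)=0$.
\end{thm}

Let us deduce Theorem \ref{thmB}. Taking a product, we may use the same $\mathfrak s$ for all $\sigma$. Put
$$g=R_1\Phi-\langle z_f,z_f\rangle_\alpha R_2f\in\cM\cap\iota(\cN).$$
Proposition \ref{analytic} and Lemma \ref{fin} give
$$(\ft'g)|_M=R_2(\Psi_{\rm fin}-\Psi)=R_2\sum_\sigma\Psi_\sigma.$$
So $e((\mathfrak s\ft'g)|_M)=0$, by Theorem \ref{local} and Lemma \ref{fredholm}. By Lemma \ref{chebotarev}, $eg=0$. Now $R_1$ is invertible on $\m$-primary series, and $ef$ is killed by $\m$. Hence
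$$e\Phi=\left(\prod_{v\mid p}\frac{(\alpha_v-1)(\alpha_v-\epsilon(\PP_v))^2}{\alpha_v^2(\alpha_v+1)}\right)\langle z_f,z_f\rangle_\alpha\,ef.$$
Taking first coefficients, and using \eqref{deriv} and Lemma \ref{classical}, we obtain Theorem \ref{thmB}.

\section{$p$-adic heights at places above $p$}\label{above}

Fix $\sigma$, with restriction $\tau$ to $F$ and associated place $v$. We extend scalars along $\sigma$ and omit it from the notation. Let $\varpi$ be the image under $\tau$ of a uniformizer of $F_v$.

\subsection{The ordinary locus}

Let $X'\to X$ be a Galois covering, with group $\Delta$, by a Shimura curve whose level is maximal at $p$ and sufficiently small outside $p$. Let $X_0'\to X'$ be the covering of Iwahori level at $v$. We recall some standard facts. For the integral models and the Serre-Tate theorem see \cite{Car}, and for canonical subgroups see \cite{GK} and \cite[\S2]{Kas}.

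\begin{enumerate}
\item[(a)] The curve $X'$ has a smooth model at $v$. Let $\nu\in[0,1]$ be the measure of supersingularity, normalized so that $\varpi$ has valuation $1$. For rational $\rho<1$ the set $X'(\rho)=\{\nu\leq\rho\}$ is affinoid, and $X'(0)$ is the ordinary locus. The Hecke correspondences prime to $v$ preserve these sets.

\item[(b)] For $\rho<q_v/(q_v+1)$, the canonical subgroup gives a finite \'etale map $\varphi:X'(\rho/q_v)\to X'(\rho)$ of degree $q_v$. It lifts Frobenius, and commutes with $\Delta$ and with the Hecke correspondences prime to $v$. In Serre-Tate coordinates it is multiplication by a uniformizer on a Lubin-Tate group. So $d\varphi/\varpi$ is an isomorphism on the formal ordinary locus.

\item[(c)] There is also a function $\nu:X_0'\to[0,1]$, and the Atkin-Lehner map $\mathrm w$ replaces it by $1-\nu$. For $\rho$ as in (b), the locus $\{\nu\leq\rho\}$ in $X_0'$ is identified with $X'(\rho)$, and on it the Hecke correspondence $\mathrm U$ at $v$ is $\varphi^{-1}$. If $\nu(y)\leq q_v/(q_v+1)$, the points of $\mathrm U(y)$ have $\nu=\nu(y)/q_v$. Otherwise $q_v-1$ of them have $\nu=1-\nu(y)$. The remaining one is $\mathrm w\varphi\mathrm w(y)$, and has $\nu=1-q_v(1-\nu(y))$. These descriptions of $\mathrm U$ hold up to the action of the centre, which is trivial on $\Delta$-invariant sections.
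\end{enumerate}

Let $u$ denote the trace along $\varphi$, on functions and on tensor powers of $\Omega=\Omega^1$. It is compact on $\OF(X'(\rho))$ for small $\rho>0$, since it factors through restriction to $X'(\rho/q_v)$.

\subsection{The norm relation}

The vertices of the Bruhat-Tits tree at $v$ parametrize the CM points which are $v$-isogenous to a given Heegner point. Those of conductor prime to $v$ form the \emph{core}. It is a line of conjugates over $E$ if $v$ splits, and a single vertex if $v$ is inert. For $j\geq2$, put
$$\eta_j=\big(\TN(\PP_v^j)-(1+\epsilon(\PP_v))\TN(\PP_v^{j-1})+\epsilon(\PP_v)\TN(\PP_v^{j-2})\big)\eta.$$

\begin{lem}\label{norm}
For each small $\rho>0$ and all large $j$, the divisor $\eta_j$ is supported in the image of $X'(\rho)$, and $\eta_{j+1}$ is obtained from it by applying the correspondence $\varphi^{-1}$. If $v$ splits, the support of $\cD$ is ordinary and stable under $\varphi$. If $v$ is inert, it is supersingular.
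\end{lem}

\begin{dem}
The correspondence $\TN(\PP_v^j)$ is the sum over the vertices at distance $j,j-2,\dots$. It follows that $\eta_j$ arises from $\eta$ by replacing each Heegner point $x$ by the vertices at distance $j$ from the core whose nearest core vertex is $x$. This is immediate if $v$ is inert. If $v$ splits it is the inclusion-exclusion of \cite[\S11.3]{Ma}.

By the theory of quasi-canonical liftings (\cite{Gr}, \cite[\S2]{Zh}), a vertex at distance $j\geq1$ from the core has $\nu=0$ if $v$ splits, and $\nu=q_v^{1-j}/(q_v+1)$ if $v$ is inert. In both cases its canonical subgroup is the edge pointing to the core. So $\varphi^{-1}$ gives its $q_v$ neighbours at distance $j+1$.

The points of $\cD$ have conductor prime to $v$. They are supersingular if $v$ is inert. If $v$ splits they are canonical liftings, and $\varphi$ maps each of them to a conjugate over $E$.
\end{dem}

\subsection{Local heights as overconvergent functions}

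Let $G$ be a Coleman primitive of $\omega=\omega_{\cD}$. We pull both back to $X'$.

\begin{prop}\label{green}
There are $k\geq1$ and $\rho>0$ such that, for $R_0(x)=x^k(x^k-1)(x-\beta_v)$, the function $R_0(u)G$ agrees outside a finite set with an element $G_0$ of $\OF(X'(\rho))^\Delta$.
\end{prop}

\begin{dem}
Take $\rho$ so small that $\omega$ has no supersingular pole in $X'(\rho)$. By Lemma \ref{norm}, $\varphi$ maps the finite set of remaining poles to itself. So $\varphi^{2k}=\varphi^k$ on this set when $k$ is sufficiently divisible. The trace preserves simple poles, and acts on residue divisors by $\varphi_*$. Hence $R_0(u)\omega$ is holomorphic on $X'(\rho)$.

Let $C_0$ be the ordinary locus of the special fibre of $X'$, and $C_1\subset C_0$ the complement of the reductions of the poles. On $H^1_{\rm rig}(C_1)$ we have $u\varphi^*=q_v$, that is, $u=q_v\Fr^{-1}$. By \eqref{eigen}, the class of $\omega$ is the sum of a class with $\Fr=\alpha_v$ and a class with $\Fr^k=q_v^k$, for $k$ sufficiently divisible. The first is killed by $u-\beta_v$, and the second by $u^k-1$. The map $H^1_{\rm rig}(C_0)\to H^1_{\rm rig}(C_1)$ is injective. So, after shrinking $\rho$, we have $R_0(u)\omega=dG_1$ with $G_1\in\OF(X'(\rho))$.

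It remains to compare primitives. As $X$ has good reduction, $G$ is a primitive in the sense of Berkovich \cite{Berk} away from the poles. His sheaf of functions contains the analytic functions and is stable under pull-back, and its sections with zero differential are locally constant for the Berkovich topology. Pass to a finite \'etale covering of $X'(\rho)$ which splits $\varphi^{2k+1}$. There $R_0(u)G-G_1$ is, outside a finite set, a linear combination of pull-backs of $G$ and $G_1$, with zero differential. So it is locally constant. Removing finitely many rigid points does not disconnect a smooth curve. Hence $R_0(u)G-G_1$ is constant on each connected component of $X'(\rho)$. Finally $R_0(u)G$ is $\Delta$-invariant, because $G$ is.
\end{dem}

Call a non-zero $h\in\OF(X'(\rho))^\Delta$, with $\rho>0$, a \textbf{companion form} if
$$uh=\alpha_vh,\qquad\TN(Q)h=a(Q,f)h\quad\text{for all }Q\nmid M.$$

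\begin{prop}\label{reduce}
If there is no companion form, then Theorem \ref{local} holds for $\sigma$.
\end{prop}

\begin{dem}
Take $\rho$ as in Proposition \ref{green} and $j$ large as in Lemma \ref{norm}. Put $\cD''=\TN(Q_0Q_1)\ft\eta_j$ and
$$\mathfrak s=R_0(U_v)\,U_v^{j-2}(U_v-1)(U_v-\epsilon(\PP_v)).$$
Then $\mathfrak s\notin\m$, because $\alpha_v$ is not $0$, $\beta_v$ or a root of unity. For $I$ prime to $M\PP_v$ and $i\geq0$, Lemma \ref{norm} and Proposition \ref{green} give
\begin{equation}\label{matrix}
a(I\PP_v^i,\mathfrak s\Psi_\sigma)=(\TN(I)u^iG_0)(\cD'').
\end{equation}
No singularity of $G$ or of its traces is met here, since all points of evaluation have conductor divisible by $Q_0$.

Consider the Banach space
$$\cB=\OF(X'(\rho))^\Delta[U_{v'}:v'\neq v]\big/\big(U_{v'}^2-\TN(\PP_{v'})U_{v'}+q_{v'}\big).$$
It is a finite sum of copies of $\OF(X'(\rho))^\Delta$, indexed by the squarefree monomials in the $U_{v'}$. We make it a $\TT_M$-module by letting $U_v$ act as $u$ and $\T(Q)$ as $\TN(Q)$. Then $U$ is compact. Define a continuous linear form $\mu$ on $\cB$ by
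$$\mu\Big(\prod_{v'\in S}U_{v'}\cdot h\Big)=\Big(\prod_{v'\in S}\TN(\PP_{v'})\,h\Big)(\cD''),$$
for each set $S$ of places $v'\neq v$ above $p$. The map $\iota(b)=\sum_I\mu(\T(I)b)q^I$ is $\TT_M$-linear. The powers of $U_{v'}$ satisfy the same recursion as the $\TN(\PP_{v'}^i)$. So \eqref{matrix} says that $\mathfrak s\Psi_\sigma=\iota(G_0)$, and this series is Fredholm.

If $e(\mathfrak s\Psi_\sigma)\neq0$, then the finite dimensional module $\pi\cB$ contains a non-zero vector killed by $\m$. Any non-zero coordinate of this vector is a companion form.
\end{dem}

\subsection{Absence of companion forms}

The next proposition completes the proof. Results of this kind are known for modular curves \cite{Kis,BE} and for unitary Shimura curves \cite{Ding}. We give a proof in our setting. It uses Coleman's method of changing the weight \cite{Col} and Kisin's idea of following a crystalline period \cite{Kis}.

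\begin{prop}\label{companion}
If a companion form exists, then $H_{\tau,f}^{\Fr=\alpha_v}=\Fil^1H_{\tau,f}$. So there is none when $\alpha$ is non-critical.
\end{prop}

\begin{dem}
\emph{Step 1: a lifted Hasse invariant.} By (b), the reduction of $d\varphi/\varpi$ is an isomorphism $\Omega^{q_v}\to\Omega$ on the ordinary locus of the special fibre. Its inverse is a trivialization $H$ of $\Omega^{q_v-1}$, invariant under $\Delta$ and under the Hecke correspondences prime to $v$. Lift $H$ to a rational section on the smooth model, and let $\cE$ be the product of its $\Delta$-translates. For small $\rho$, it trivializes $\Omega^c$ on $X'(\rho)$, where $c=(q_v-1)\#\Delta$.

Write $\varphi^*\cE=\varpi^c\fe\,\cE$. On the ordinary locus, $\varpi^{-c}\varphi^*\cE$ reduces to $H^{q_v\#\Delta-c}=H^{\#\Delta}$, which is the reduction of $\cE$. So $|\fe-1|<1$ on $X'(0)$, and hence on $X'(\rho/q_v)$ after shrinking $\rho$.

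\emph{Step 2: eigenforms of large weight.} Let $k$ run through the powers of $p$, and put $m=ck$. On $\OF(X'(\rho))^\Delta$ define commuting operators
$$u_kh=u(\fe^{-k}h)=\varpi^m\cE^{-k}u(\cE^kh),\qquad\T_k(Q)h=\cE^{-k}\TN(Q)(\cE^kh).$$
As $k\to\infty$ we have $u_k\to u$ in norm. The two pull-backs of $\cE$ to the correspondence $\TN(Q)$ are congruent modulo $\varpi$ on the ordinary locus. Therefore $\T_k(Q)\to\TN(Q)$ for the sup norm on $X'(0)$, uniformly in $Q$, and all these operators have norm at most $1$ for it.

Let $C$ be the generalized $\alpha_v$-eigenspace of $u$. By Riesz theory in families \cite[Part A]{Col}, for large $k$ there are projectors $\pi_k$, limits of polynomials in $u_k$, which tend to the projector onto $C$. Their images $C_k$ are stable under the $\T_k(Q)$, and $\pi_k$ identifies $C$ with $C_k$. Restriction to $X'(0)$ is injective. So the matrices of $u_k$ and $\T_k(Q)$ on $C_k$ tend to those of $u$ and $\TN(Q)$ on $C$, uniformly in $Q$.

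These commuting matrices can be made triangular over one finite extension of $\Q_p$, since their size is fixed. The flag variety over this field is compact, so the triangularizing flags converge along a subsequence. The eigenvalues of the companion form occupy one diagonal position in the limit. We thus obtain $\Delta$-invariant eigenforms $g_k\in H^0(X'(\rho),\Omega^m)$ with
$$ug_k=\gamma_kg_k,\qquad\TN(Q)g_k=a_k(Q)g_k,$$
where $\varpi^m\gamma_k\to\alpha_v$, and $a_k(Q)\to a(Q,f)$ uniformly in $Q$. In particular $|\gamma_k|\to\infty$.

\emph{Step 3: classicality.} We show that $g_k$ extends to $X_0'$ for large $k$; compare \cite{Kas}. By (c), iterating $g_k=\gamma_k^{-1}\mathrm Ug_k$ extends it to $\{\nu<1\}$. So $g'=\mathrm w^*g_k$ is defined on the annuli $\{0<\nu\leq\rho\}$ of $X'(\rho)$. Again by (c), the eigenvalue equation near $\nu=1$ says that $\gamma_kg'-\varphi^*g'$ extends holomorphically to $X'(\rho/q_v)$.

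For $\psi\in H^0(X'(\rho),\Omega^{1-m})$, let $\lambda(\psi)$ be the sum of the residues of $g'\psi$ along these annuli. This is a continuous linear form. By the residue theorem and the compatibility of residues with traces,
$$\gamma_k\lambda(\psi)=\sum\Res(\varphi^*g'\cdot\psi)=\lambda(u\psi).$$
Writing $\psi=\cE^{-k}\psi_0$, we have $u\psi=\varpi^m\cE^{-k}u(\fe^k\psi_0)$. So, for the norm of $\psi_0$, the operator $u$ is bounded independently of $k$. As $|\gamma_k|\to\infty$, we get $\lambda=0$ for large $k$. By Serre duality, this is the condition for $g'$ to extend to $X'(\rho)$. Hence $g_k$ extends to $X_0'$, and is algebraic.

\emph{Step 4: Galois representations.} By Jacquet-Langlands, $g_k$ gives a Hilbert cusp form with trivial central character, of weight $2m$ at $\tau$ and $2$ at the other embeddings. It has an Iwahori-fixed vector at $v$ with eigenvalue $\gamma_k\neq\pm1$, so it is unramified at $v$. Let $V_k$ be its Galois representation, normalized so that Frobenius at $Q$ has characteristic polynomial $x^2-a_k(Q)x+|Q|$. By \cite{Sai,Ski}, it is crystalline at $v$ and $\gamma_k$ is an eigenvalue of $\Fr$. Its Hodge filtration jumps at $1-m,m$ for $\tau$, and at $0,1$ for the other embeddings of $F_v$.

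Let $V_f$ be the $f$-part of $H^1_{et}(X_{\overline F},\Qpb)$. The $\tau$-component of its filtered Frobenius module is $H_{\tau,f}$. By Chebotarev, $\tr V_k\to\tr V_f$ uniformly. Since $V_f$ is absolutely irreducible, we can choose bases in which $V_k\to V_f$ uniformly.

Let $\chi$ be the inverse of the Lubin-Tate character of $F_v$ for our uniformizer, composed with $\tau$. It is crystalline with $\Fr=\varpi$. Its filtration jumps at $1$ for $\tau$, and at $0$ elsewhere. Since $m$ is divisible by $(q_v-1)k$, we have $\chi^m\to1$. So, on the Galois group of $F_v$,
$$(V_k\otimes\chi^{m-1},\ \varpi^{m-1}\gamma_k)\longrightarrow(V_f\otimes\chi^{-1},\ \alpha_v/\varpi).$$
This convergence takes place in the product of the generic fibre of a framed deformation space with $\mathbb G_m$.

Let $\mathcal R(a)$ be the crystalline $(\varphi,\Gamma)$-module of rank one with $\Fr=a$ and all jumps equal to $0$. The condition
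$$\mathrm{Hom}(\mathcal R(a),D^\dagger_{\rm rig}(V))\neq0$$
on a pair $(V,a)$ is closed. Indeed, the cohomology of a family of $(\varphi,\Gamma)$-modules is a perfect complex compatible with base change \cite[\S4.4]{KPX}. For crystalline $V$, Berger's equivalence \cite{Berg} shows that the condition holds if and only if $D_{\rm cris}(V)$ has a Frobenius-stable submodule of rank one, with $\Fr=a$, which lies in $\Fil^0$ at every embedding.

All the jumps of $V_k\otimes\chi^{m-1}$ are non-negative, so the pairs on the left satisfy the condition. Hence so does the limit. At the embedding $\tau$, this says that the $\alpha_v$-eigenline of $H_{\tau,f}$ lies in $\Fil^1$.
\end{dem}

Propositions \ref{reduce} and \ref{companion} prove Theorem \ref{local}, and with it Theorem \ref{thmB}.

\end{document}
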